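\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\pe}{\PP E^\vee}
\newcommand{\pv}{\PP V^\vee}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\git}{/\!\!/}
\newcommand{\Sbar}{\overline{S}_{g,r,d}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\length}{length}
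\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Chow stability and moduli of scrolls]{Chow stability and compact moduli of scrolls over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Chow stability; scroll; Gieseker bundle; generated coherent system}
\subjclass{Primary 14H60; Secondary 14L24, 14D20.}

\begin{document}

\begin{abstract}
Mumford obtained the moduli space of stable curves as a quotient of a Chow variety. We carry out the corresponding construction for scrolls of any dimension over curves of genus $g \ge 2$, in large degree and in any characteristic. We show that the Chow semistable limits of linearly normal scrolls are exactly the scrolls of those Gieseker bundles over semistable curves which satisfy an explicit numerical condition, and we determine which of them are Chow stable. This gives a normal projective moduli space of scrolls, with a morphism to $\overline{M}_g$. Over a smooth curve the condition is slope semistability of the bundle. Over a nodal curve, a slope stable bundle can have a Chow unstable scroll.
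\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a very ample vector bundle of rank $r$ and degree $d$ over a smooth curve $C$ of genus $g \ge 2$, with $H^1(C,E) = 0$. Fix a vector space $V$ of dimension $n := d - r(g-1)$. An isomorphism $V \cong H^0(C,E)$ embeds $\pe$ in $\pv$ as a scroll of dimension $r$ and degree $d$. We write $\cS$ for the closure of the set of all such scrolls in the Chow variety of $\pv$. The quotient $\cS \git \SL(V)$ is a projective variety. To interpret it as a moduli space, one must know which cycles in $\cS$ are Chow semistable.

For $r = 1$ and large $d$, the answer is due to Mumford \cite{Mum}, Gieseker \cite{Gie82} and Caporaso \cite{Cap}; see also \cite{LW}. The semistable cycles are nodal curves whose multidegree satisfies the ``basic inequality'', and the quotient compactifies the universal Jacobian over $\overline{M}_g$. In higher dimension, Chow semistable limits are much harder to control, as the work of Wang and Xu \cite{WX} shows.

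For $r \ge 2$, the results we know of concern smooth scrolls. Morrison \cite{Mor} showed that, for suitable polarisations, a ruled surface is Chow stable if and only if the bundle is stable. Over $\mathbb{C}$, Seyyedali \cite{Sey} proved that high twists of a stable bundle of any rank give Chow stable scrolls, and asymptotic Chow stability is treated in \cite{DZ}. In \cite{CHL} and \cite[Question 1.3]{CH} it is asked whether linearly (semi)stable scrolls are Chow (semi)stable. The motivation given by Castorena and Hitching \cite{CH} is the prospect of a moduli theory for scrolls parallel to Mumford's for curves.

Our purpose is to construct this theory in large degree, including the boundary. We need two definitions. From now on, a \textsl{curve} is a connected nodal projective curve $C$ of arithmetic genus $g \ge 2$, and $E$ is a bundle of rank $r \ge 2$ and degree $d$ over $C$. We write $C_i$ for the normalised components and $E_i$ for the pullback of $E$ to $C_i$, and we set
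\[
d_i \ := \ \deg E_i , \qquad \omega_i \ := \ \deg \omega_C|_{C_i} , \qquad m \ := \ \frac{d}{r(2g-2)} .
\]
A component is \textsl{exceptional} if $\omega_i = 0$; that is, if it is smooth and rational and contains exactly two nodes. A \textsl{chain} is a connected union of exceptional components. Its \textsl{ends} are the two nodes where it meets the rest of $C$. The following notion comes from \cite{Gie84} and \cite{NS}.

\begin{definition}
We call $(C,E)$ a \textsl{Gieseker pair} if $\omega_i \ge 0$ for all $i$, and for each maximal chain $T$ the bundle $E|_T$ is generated, has positive degree on every component of $T$, and has no nonzero section vanishing at both ends of $T$.
\end{definition}

A \textsl{filtration} $G$ of $(C,E)$ consists of subbundles $E_i = G_{i,0} \supseteq G_{i,1} \supseteq \cdots$ for each $i$, with $G_{i,t} = 0$ for $t \gg 0$. The \textsl{weights} on $C_i$ are the integers $t$, counted with multiplicity $\rk (G_{i,t}/G_{i,t+1})$. At a node $p$, the two branches give two filtrations of the fibre $E|_p$. Choose a basis adapted to both, and let $\delta_j(p)$ be the difference between the two weights of the $j$th basis vector. We set
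\begin{align*}
A(G) \ &:= \ \sum_i \sum_{t \ge 1} \left( d_i \rk G_{i,t} - r \deg G_{i,t} \right) + \frac12 \sum_p \sum_{j<l} |\delta_j(p) - \delta_l(p)| , \\
B(G) \ &:= \ \sum_i \sum_{t \ge 1} \left( m \omega_i \rk G_{i,t} - \deg G_{i,t} \right) + \frac12 \sum_p \sum_j |\delta_j(p)| .
\end{align*}

\begin{definition} \label{DefnBalanced}
A Gieseker pair is \textsl{balanced} if every filtration $G$ satisfies either $A(G) > 0$, or $A(G) = 0$ and $B(G) \ge 0$. It is \textsl{stably balanced} if moreover $A(G) = B(G) = 0$ only when the weights of $G$ on the nonexceptional components are all equal to a single number.
\end{definition}

In rank one $A$ vanishes, and $B \ge 0$ is the basic inequality. If $C$ is smooth then $A = rB$, and (stably) balanced means that $E$ is semistable (stable). Here is our main result.

\begin{theorem*}[Theorems \ref{Main} and \ref{Moduli}]
There is an integer $d_0(g,r)$ such that the following holds for $d \ge d_0(g,r)$, over any algebraically closed field.
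\begin{enumerate}
\item[(a)] A cycle in $\cS$ is Chow semistable (resp., stable) if and only if it is the image of $\pe$ under the complete linear system, for a balanced (resp., stably balanced) pair $(C,E)$. Every balanced pair occurs, and it is determined by its cycle.
\item[(b)] Balanced pairs have a normal irreducible projective moduli space $\Sbar$. There is a finite bijective morphism $\Sbar \to \cS \git \SL(V)$, and a morphism $\Sbar \to \overline{M}_g$ sending $(C,E)$ to the stable model of $C$.
\end{enumerate}
\end{theorem*}

In particular, a Chow semistable limit is reduced. It consists of one scroll for each component of a stable curve, together with chains of cones over Segre varieties $\PP^1 \times \PP^{a-1}$, each chain having total degree at most $r$.

Over $M_g$, the variety $\Sbar$ is the universal moduli space of semistable bundles. This was compactified by Pandharipande \cite{Pan} using slope semistable torsion free sheaves, and by Schmitt \cite{Sch} using Gieseker pairs embedded in a Grassmannian. Neither construction uses Chow forms of scrolls, and the condition these impose at the boundary differs from slope stability (Example \ref{StableUnstable}).

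The paper is organised as follows. In {\S} \ref{Prelims} we express the Chow weights of a scroll through Buchsbaum--Rim multiplicities, and bound these by an inequality of Lech type. In {\S} \ref{Limits} we show that a Chow semistable limit comes from a Gieseker pair. This is the analogue of Gieseker's potential stability theorem \cite{Gie82}; we prove it using the cohomology of a smoothing, and so avoid any analysis of the singularities of the cycle. In {\S} \ref{Weights} we compare Chow weights with $A$ and $B$ for a class of filtrations of $V$ which we call tame. In {\S} \ref{Classification} we show that only tame filtrations need to be tested, and deduce the theorem. As in \cite{Mum} and \cite{Cap}, the method there is to compare a given degeneration with a Chow semistable one. Finally, in {\S} \ref{Comparison} we return to slope stability and linear stability.

We do not compute $d_0(g,r)$. The proof needs one Chow semistable scroll of each large degree, which we take from \cite{Sey}, and that result is not effective.

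\section{Preliminaries} \label{Prelims}

We work over an algebraically closed field $\kk$. The word ``bounded'' and the symbol $O(1)$ refer to bounds depending only on $g$ and $r$, and $d$ is always assumed large in comparison with all such bounds. We write
\[
\nu \ := \ \frac{d}{n} , \qquad \varepsilon \ := \ \nu - 1 , \qquad \eta \ := \ (r+1) \varepsilon ; \qquad \hbox{then} \quad \nu \ = \ 2 m \varepsilon .
\]
Thus $\eta$ is positive and small. A \textsl{branch} is a point of some $C_i$ lying over a node. For a subcurve $Z$, we denote by $Z^c$ the complementary subcurve, and by $d_Z$ and $\omega_Z$ the degrees of $E$ and $\omega_C$ on $Z$. The extreme Harder--Narasimhan slopes of a bundle are written $\mu_{\min}$ and $\mu_{\max}$. We will use that a generated bundle $F$ over a smooth curve satisfies $h^0(F) \le \deg F + \rk F$.

\subsection{Scrolls and their limits}

Let $\Gr(V)$ be the Grassmannian of $r$-dimensional quotients of $V$. A map $C \to \Gr(V)$ is given by a bundle $E$ and a linear map $V \to H^0(C,E)$ whose image generates $E$. It induces maps $\psi_i \colon \PP E_i^\vee \to \pv$, and so a cycle
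\[
X(E,V) \ := \ \sum_i (\psi_i)_* [\PP E_i^\vee]
\]
of dimension $r$ and degree $d$. Formation of this cycle commutes with specialisation.

Let $\cH$ be the open subscheme of the Hilbert scheme of $\Gr(V)$ parametrising curves of degree $d$ for which $V \to H^0(C,E)$ is bijective. The stack of all pairs $(C,E)$ is smooth and irreducible, and smooth curves are dense in it. Since $\cH$ is a $\GL(V)$-torsor over an open substack, $\cH$ has the same properties. Taking Chow forms gives a dominant morphism $\cH \to \cS$.

Let $R$ be a complete discrete valuation ring with residue field $\kk$ and fraction field $K$, possibly of mixed characteristic. Let $E_K$ be a generated bundle with $H^1(E_K) = 0$ over a smooth curve $C_K$, and let $\Lambda \subset H^0(E_K)$ be an $R$-lattice. After a finite extension of $K$, the map $C_K \to \Gr(\Lambda \otimes K)$ extends to a stable map $\cC \to \Gr(\Lambda)$, by \cite{AO}. We call its special fibre $(C,E,V)$, where $V = \Lambda \otimes \kk$, a \textsl{limit}. Every point of $\cH$ is a limit, and every point of $\cS$ is the cycle of a limit.

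We say that $\Lambda$ is \textsl{semistable} if $X(E,V)$ is Chow semistable. If the scroll of $E_K$ is Chow semistable, then after a finite extension of $K$ a semistable lattice exists. This is semistable reduction in GIT; see \cite[Lemma 5.3]{Mum}, and \cite{Ses} for the invariant theory needed in mixed characteristic.

\subsection{Chow weights}

The Chow form $\Phi$ of $X(E,V)$ is a polynomial in $r+1$ vectors of $V$, of degree $d$ in each. Let $V_\bullet$ be a decreasing filtration with $V_t = V$ for $t \le 0$ and $V_t = 0$ for $t \gg 0$. Choose an adapted basis $v_1, \ldots, v_n$, with weights $\lambda_1, \ldots, \lambda_n$. A monomial of total degree $\alpha_a$ in the $a$th coordinates, for $1 \le a \le n$, has weight $\langle \alpha, \lambda \rangle$. Let $\vol(V_\bullet)$ be the largest weight of a monomial of $\Phi$, and set
\[
w(V_\bullet) \ := \ \vol(V_\bullet) - (r+1) \nu \sum_{t \ge 1} \dim V_t .
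\]
A filtration is \textsl{trivial} if all its weights are equal. By the Hilbert--Mumford criterion, $X(E,V)$ is Chow semistable (resp., stable) if and only if $w(V_\bullet) \ge 0$ (resp., $> 0$) for every nontrivial $V_\bullet$.

Let $F_{i,t} \subseteq E_i$ be the subsheaf generated by $V_t$, and let $G_{i,t}$ be its saturation. We call the filtration $G$ of $(C,E)$ the \textsl{saturation} of $V_\bullet$. Consider the $\cO_{C_i}[z]$-modules
\begin{equation} \label{Rees}
\bigoplus_{t \in \mathbb{Z}} z^{-t} F_{i,t} \ \subseteq \ \bigoplus_{t \in \mathbb{Z}} z^{-t} G_{i,t} .
\end{equation}
Let $x \in C_i$ have local coordinate $u$. Completing at $(x,0)$, we obtain a submodule $M_x$ of a free $\kk[[u,z]]$-module $N_x$ of rank $r$. Its colength is $\ell_x := \sum_t \length_x (G_{i,t}/F_{i,t})$.

For a submodule $M$ of finite colength in such a free module $N$, let $M^q$ be the image of $S^q M$ in $S^q N$. The \textsl{Buchsbaum--Rim multiplicity} of $M$ is
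\[
e(M) \ := \ \lim_{q \to \infty} \frac{(r+1)!}{q^{r+1}} \length \left( S^q N / M^q \right) .
\]
We write $e_x := e(M_x)$. For direct sums of ideals, $e$ is a sum of mixed multiplicities \cite{KR}. We will use the formulas
\begin{equation} \label{Mixed}
e \Big( \bigoplus_j I_j \Big) = \sum_{j \le l} e(I_j | I_l) \qquad \hbox{and} \qquad e \big( (u^a, z^b) \,|\, (u^{a'}, z^{b'}) \big) = \min (ab', a'b) .
\end{equation}

\begin{lemma} \label{Volume}
We have $\vol(V_\bullet) = \sum_i \vol_i$, where
\[
\vol_i \ := \ \sum_{t \ge 1} \left( d_i \rk G_{i,t} + \deg G_{i,t} \right) - \sum_{x \in C_i} e_x .
\]
Moreover, $\vol_i$ does not decrease if $F_{i,\bullet}$ is replaced with a filtration of $E_i$ by larger generated subsheaves.
\end{lemma}

\begin{proof}
Extend (\ref{Rees}) to sheaves $\cM \subseteq \cN$ on $C_i \times \PP^1$ which agree with the pullback of $E_i$ away from $z = 0$. On a suitable blowup of $\PP E_i^\vee \times \PP^1$, the sheaf $\cM$ generates a line bundle $\cL$, isomorphic to $\cO(1)$ away from $z = 0$. Chow forms are multiplicative, and by \cite[Theorem 2.9]{Mum} the contribution of $C_i$ to $\vol(V_\bullet)$ is $\cL^{r+1}$. By asymptotic Riemann--Roch (see also \cite{KT}),
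\[
\cL^{r+1} \ = \ c_1(\cN)^2 - c_2(\cN) - \sum_x e_x .
\]
Refine $G_{i,\bullet}$ to a full flag, with quotients $L_j$ of weight $\tau_j$. Then $\cN$ is an iterated extension of the line bundles $L_j \boxtimes \cO(\tau_j)$, so $c_1(\cN)^2 - c_2(\cN) = \sum_j \tau_j (d_i + \deg L_j)$. This is the stated formula.

Larger generated subsheaves give, on a common blowup, a line bundle $\cL' = \cL(D)$ where $D$ is effective and lies over $z = 0$. Both $\cL$ and $\cL'$ are nef on that fibre. Hence $(\cL')^{r+1} - \cL^{r+1} = \sum_{a=0}^r D \cdot \cL^a \cdot (\cL')^{r-a} \ge 0$.
\end{proof}

\subsection{A local inequality}

The next lemma sharpens Lech's inequality by a term which only involves the restriction to $u = 0$. Related bounds for ideals and for mixed multiplicities are in \cite[{\S} 3]{Mum} and \cite{MaS}. The reduction to a direct sum of ideals is also used in \cite{NW}.

\begin{lemma} \label{Lech}
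Let $O = \kk[[u,z]]$, and let $M \subseteq N = O^{\oplus r}$ have finite colength $\ell$. Write $N/(M + uN) \cong \bigoplus_{j=1}^r \kk[[z]]/(z^{h_j})$. Then
\[
(r+1) \ell - e(M) \ \ge \ \frac{r+1}{2} \sum_j h_j + \frac12 \sum_{j<l} |h_j - h_l| ,
\]
with equality if $M = \bigoplus_j (u, z^{h_j})$.
\end{lemma}

\begin{proof}
We may assume that $h_1 \ge \cdots \ge h_r$. The right hand side is then $\sum_j (r+1-j) h_j$, and the statement on equality follows from (\ref{Mixed}).

Let $I, J \subseteq O$ be ideals of finite colength, with multiplicities $a_P$ and $b_P$ at the infinitely near points $P$. By Noether's formula, $e(I|J) = \sum a_P b_P$ and $\length O/(I,u) \le \sum a_P$. By the Hoskin--Deligne formula \cite[{\S} 14.5]{HS} for the integral closure, $\length O/I \ge \sum \binom{a_P+1}{2}$, and similarly for $J$. For integers $a$ and $b$ we have $ab \le \binom{a+1}{2} + \binom{b+1}{2} - a$, because $(a-b)(a-b-1) \ge 0$. Therefore,
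\begin{equation} \label{Ideals}
e(I|J) \ \le \ \length O/I + \length O/J - \length O/(I,u) .
\end{equation}

Choose a basis $f_1, \ldots, f_r$ of $N$ such that $M + uN = \bigoplus_j (u, z^{h_j}) f_j$. Let $I_j$ be the ideal of $f_j$-coefficients of elements of $M \cap (O f_1 + \cdots + O f_j)$. Then $I_j \subseteq (u, z^{h_j})$ and $\sum_j \length O/I_j = \ell$. For the lexicographic order, the module of leading terms of $M^q$ contains $(\bigoplus_j I_j f_j)^q$. Thus $e(M) \le e(\bigoplus_j I_j)$. By (\ref{Mixed}) and (\ref{Ideals}),
\[
e(M) \ \le \ \sum_{j \le l} \left( \length O/I_j + \length O/I_l - h_j \right) \ = \ (r+1)\ell - \sum_j (r+1-j) h_j . \qedhere
\]
\end{proof}

\subsection{Structure of Gieseker pairs}

\begin{lemma} \label{Splitting}
Suppose we are given a vector bundle over a chain, and a filtration of its fibre at each end. Then the bundle splits into line bundles compatibly with both filtrations.
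\end{lemma}

\begin{proof}
Every vector bundle over a chain of projective lines is a sum of line bundles \cite{MT}. At each end, attach a further $\PP^1$, and extend the bundle over it so that the Harder--Narasimhan filtration induces the given flag. Any splitting over $\PP^1$ is compatible with the Harder--Narasimhan filtration, so it suffices to split the extended bundle.
\end{proof}

If $T$ is a maximal chain of a Gieseker pair, then each line bundle summand of $E|_T$ is either trivial, or has degree one on one component and degree zero on the others. In particular $d_T \le r$, so the numbers of components and nodes of $C$ are bounded.

We say that a Gieseker pair is \textsl{uniform} if for every $i$, all Harder--Narasimhan slopes of $E_i$ are $m \omega_i + O(1)$. The implied constant is to be taken large enough for Lemma \ref{BalancedUniform} and Theorem \ref{Potential}. For $C_i$ nonexceptional, we call a subsheaf $F \subseteq E_i$ \textsl{positive} if $F = 0$ or $\mu_{\min}(F) \ge m/2$. In a uniform pair we have $\mu_{\max}(F) \le m \omega_i + O(1)$, whence
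\begin{equation} \label{PosCrit}
\deg F \ \ge \ m \omega_i \rk F - O(1) \quad \Longrightarrow \quad F \hbox{ is positive.}
\end{equation}

\begin{lemma} \label{BalancedUniform}
A balanced pair is uniform.
\end{lemma}

\begin{proof}
Give weight one to a subbundle of $E_i$, and weight zero to everything else. Then $A \ge 0$ shows that $\mu_{\max}(E_i) \le d_i / r + O(1)$. If the subbundle is $E_i$ itself then $A = 0$, and $B \ge 0$ gives $d_i \le r m \omega_i + O(1)$. Since $\sum d_i = \sum r m \omega_i$, the lemma follows.
\end{proof}

\begin{lemma} \label{Vanishing}
Let $(C,E)$ be a uniform Gieseker pair. Let $F_i \subseteq E_i$ be subsheaves which, at the two branches of each node $p$, have the same image $U_p \subseteq E|_p$. Suppose that $F_i$ is positive for each nonexceptional $C_i$, and that for each maximal chain $T$ there is a subspace of $H^0(E|_T)$ which generates $F_i$ for all $C_i \subseteq T$. Let $F \subseteq E$ be the sheaf of sections which lie in $F_i$ on every $C_i$. Then $H^0(F)$ generates each $F_i$, and
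\[
h^0(F) \ = \ \sum_i \chi(F_i) - \sum_p \dim U_p .
\]
\end{lemma}

\begin{proof}
As $F$ is the kernel of a surjection $\bigoplus F_i \to \bigoplus U_p$, the right hand side is $\chi(F)$. Let $\Xi \subset C$ be the reduced union of the nodes and the exceptional components, and let $F'$ be the image of $F$ in $E|_\Xi$. The given sections over the chains belong to $F'$, and generate it away from a finite set. Since $H^1(\cO_\Xi) = 0$, we have $H^1(F') = 0$.

The kernel of $F \to F'$ is the direct sum, over the nonexceptional components, of the subsheaves $K_i \subseteq F_i$ of sections whose value in $E_i$ is zero at every branch. We have $\mu_{\min}(K_i) \ge m/2 - O(1)$, so $K_i$ is generated and $H^1(K_i) = 0$. Therefore $H^1(F) = 0$, and $H^0(F) \to H^0(F')$ is surjective. Thus $H^0(F)$ generates $F_i$ on each exceptional component and maps onto each $U_p$. As it contains each $H^0(K_i)$, it also generates the remaining $F_i$.
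\end{proof}

In particular, $E$ is generated and $h^0(E) = n$. For a uniform Gieseker pair, we will always identify $V$ with $H^0(C,E)$.

\begin{lemma} \label{Geometry}
A uniform Gieseker pair is embedded in $\Gr(V)$, and so defines a point of $\cH$. The cycle $X(E,V)$ is reduced, and distinct such points of $\cH$ have distinct cycles.
\end{lemma}

\begin{proof}
Write $X_i$ for the image of $\psi_i$, and $\Pi_x \subset \pv$ for the $(r-1)$-plane corresponding to $x \in C$. As in the last proof, $V \to H^0(E|_{\Xi \cup \xi})$ is surjective for each subscheme $\xi \subset C$ of length two. Thus $\xi$ is embedded in $\Gr(V)$ if it is not contained in $\Xi$. Moreover, distinct connected components of $\Xi$ have disjoint spans in $\pv$. For $x \notin \Xi$, the plane $\Pi_x$ meets neither these spans nor any other $\Pi_y$, and $\psi_i$ is an immersion along the fibre over $x$. Lastly, the line bundle summands of $E|_T$ embed a maximal chain $T$ in a product of projective lines inside $\Gr(V)$. Hence $C$ is embedded.

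If $C_i$ is exceptional, then $\psi_i$ is birational onto a possibly trivial cone over the Segre variety $\PP^1 \times \PP^{d_i - 1}$. If a node $p$ divides a chain into two parts, then the spans of the parts meet exactly in $\Pi_p$. It follows that the $X_i$ are distinct, so the cycle is reduced. It follows also that for exceptional $C_i$, the $(r-1)$-planes which $X_i$ shares with other components are exactly the planes $\Pi_p$ and $\Pi_q$ over its two nodes.

We can now recover the image of each $C_i$ in $\Gr(V)$ from the cycle. The nonexceptional components are those of degree greater than $r$. For these, $E_i(-2x)$ is generated, so any curve in $\PP E_i^\vee$ dominating $C_i$ has degree at least two. Thus the only $(r-1)$-plane in $X_i$ through a general point is the fibre. If $C_i$ is exceptional and $d_i \ge 2$, then $X_i$ has exactly one ruling by $(r-1)$-planes which includes $\Pi_p$. If $d_i = 1$, then $X_i$ is a $\PP^r$, and $C_i$ is the pencil of hyperplanes spanned by $\Pi_p$ and $\Pi_q$.
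\end{proof}

\section{Chow semistable limits of scrolls} \label{Limits}

In this section we show that a limit with Chow semistable cycle is a uniform Gieseker pair. Only three kinds of filtration are needed.

\subsection{Three consequences of Chow semistability}

\begin{lemma} \label{Tests}
Let $C \to \Gr(V)$ be a map such that $X(E,V)$ is Chow semistable.
\begin{enumerate}
\item[(a)] Let $W \subseteq V$ be a subspace, generating subsheaves $F_i \subseteq E_i$. Then
\begin{equation} \label{TestSub}
(r+1) \nu \dim W \ \le \ \sum_i \left( d_i \rk F_i + \deg F_i \right) .
\end{equation}
In particular, $V \to H^0(C,E)$ is injective. An equivalent form of (\ref{TestSub}) is
\begin{equation} \label{TestQuot}
\sum_i \left( d_i \rk (E_i/F_i) + \deg (E_i/F_i) \right) \ \le \ (r+1) \nu \dim (V/W) ,
\end{equation}
and here all the degrees on the left are nonnegative.
\item[(b)] Let $T$ be a chain with ends $p$ and $q$. If $V$ contains $W := H^0(E|_T(-p-q))$, then $W = 0$, and so $d_T \le r$.
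\item[(c)] Let $Z$ be a subcurve, $D = Z \cap Z^c$ and $k = |D|$. Let $s \ge 1$, and suppose that $E_i(-jD)$ is generated for $1 \le j \le s$ and each component $C_i$ of $Z^c$. Let $\gamma_j$ be the codimension of $V \cap H^0(E|_{Z^c}(-jD))$ in $H^0(E|_{Z^c}(-jD))$, and put $\gamma = \gamma_1 + \cdots + \gamma_s$. Then
\begin{equation} \label{TestCurve}
d_Z + \frac{rks}{2} \ \ge \ m \left( r \omega_Z - \frac{2 \gamma}{s} \right) .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $V_1 = W$ and $V_2 = 0$. Each $M_x$ has the form $\bigoplus_j (u^{a_j}, z)$, so $e_x \ge \sum_j a_j = \ell_x$ by (\ref{Mixed}). Now (\ref{TestSub}) follows from Lemma \ref{Volume}. The sheaves $E_i/F_i$ are generated, so have nonnegative degree.

(b) Write $E|_T = \bigoplus L_j$, and correspondingly $W = \bigoplus W_j$. Each $L_j$ has nonnegative degree on every component. If $\deg L_j \le 1$ then $W_j = 0$, and we set $T_j = \emptyset$. Otherwise, let $T_j$ be the smallest subchain carrying all the degree of $L_j$. Then $\dim W_j = \deg L_j - 1$. The sections in $W_j$ vanish outside $T_j$, and generate $L_j$ on $T_j$ apart from a simple base point at each end. For the filtration used in (a), Lemma \ref{Volume} and (\ref{Mixed}) give
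\[
\vol(V_\bullet) \ = \ \sum_{j \le l} \left( \deg L_j|_{T_l} + \deg L_l|_{T_j} - b_{jl} \right) ,
\]
where $b_{jl} \in \{0,1,2\}$ is the number of sides on which $T_j$ and $T_l$ have the same end.

We claim that each term is at most $\dim W_j + \dim W_l$. This is clear if $T_j$ or $T_l$ is empty. Otherwise, consider one of the two sides. Either it contributes to $b_{jl}$, or one of the two subchains has its outermost component outside the other. In both cases, one unit is subtracted from $\deg L_j + \deg L_l$. The two sides account for different units, and the claim follows. Thus $\vol(V_\bullet) \le (r+1) \dim W$. Since $\nu > 1$, we must have $W = 0$. Then $d_T - r = \chi(E|_T(-p-q)) \le 0$.

(c) Take $V_j = V \cap H^0(E|_{Z^c}(-jD))$ for $1 \le j \le s$, and $V_{s+1} = 0$. On $Z^c$, we compare the $F_{i,j}$ with the larger generated sheaves $E_i(-jD)$. For these, the module at a point of $D$ is $(u,z)^s N_x$, of multiplicity $\binom{r+1}{2} s^2$. Put $P := s d_{Z^c} - rks^2/2$. By Lemma \ref{Volume}, we have $\vol(V_\bullet) \le (r+1) P$. By Riemann--Roch,
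\[
\sum_{j=1}^s \dim V_j \ \ge \ \sum_{j=1}^s \left( d_{Z^c} + \frac{r(k - \omega_{Z^c})}{2} - jrk \right) - \gamma \ = \ P - \frac{s r \omega_{Z^c}}{2} - \gamma .
\]
Thus $w(V_\bullet) \ge 0$ implies that $\varepsilon P \le \nu ( s r \omega_{Z^c}/2 + \gamma )$. Using $\nu = 2m\varepsilon$ and $d = rm(2g-2)$, we obtain (\ref{TestCurve}).
\end{proof}

\subsection{The shape of a semistable limit}

\begin{theorem} \label{Potential}
Let $(C,E,V)$ be a limit such that $X(E,V)$ is Chow semistable. Then $(C,E)$ is a uniform Gieseker pair, and $V = H^0(C,E)$.
\end{theorem}

\begin{proof}
Let $(\cC, \cE, \Lambda)$ be the family over $R$. We replace $\cC$ with its minimal resolution. This only inserts exceptional components on which $E$ is trivial, and we contract them again at the end. By Lemma \ref{Tests} (a), the map $\Lambda \otimes \kk \to H^0(E)$ is injective. Therefore $\Lambda = H^0(\cE)$, and $V$ consists of those sections of $E$ which lift to $\cE$. As $r$ general sections generate $E$ away from a finite set,
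\begin{equation} \label{Codim}
\dim \left( H^0(E)/V \right) \ = \ h^1(E) \ \le \ rg .
\end{equation}
The main point is to prove that $h^1(E) = 0$.

\medskip
\noindent \underline{Step 1.} For each $i$, we have $\mu_{\min}(E_i) \ge d_i/r - O(1)$.

Let $Q$ be a quotient bundle of $E_i$ of minimal slope $\mu$, and take $W = \Ker (V \to H^0(Q))$. Then $E_i/F_i$ surjects onto $Q$. If their ranks are equal, then $\deg (E_i/F_i) \ge \deg Q$. If not, we use $d_i \ge \deg Q$. In either case, (\ref{TestQuot}) gives
\[
d_i \rk Q + \deg Q \ \le \ (r+1) \nu ( \deg Q + \rk Q ) .
\]
Hence $d_i \le r \mu + \eta \mu + (r+1)\nu$, and $\eta \mu \le \eta d / r$ is bounded.

\medskip
\noindent \underline{Step 2.} There are at most $(r+1) h^1(E)$ components with $\omega_i < 0$.

Such a component is smooth and rational, with a single node $p_i$ and $\omega_i = -1$. By stability of the map, $d_i > 0$. Let $W$ be the intersection of $V$ with $\bigoplus H^0(E_i(-p_i))$, the sum being taken over these components. Then $\dim W \ge \sum d_i - h^1(E)$. A generated subsheaf of $E_i(-p_i)$ has degree at most $d_i - 1$. By (\ref{TestSub}), we have $(r+1) \dim W \le \sum \left( (r+1) d_i - 1 \right)$, and the claim follows.

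In view of (\ref{Codim}), it follows that $\sum_i |\omega_i|$ is bounded. So too are the number of branches on each $C_i$, the number of nonexceptional components, and the number of maximal chains.

\medskip
In Steps 3 to 5, we suppose that the finite length $R$-module $H^1(\cE)$ is nonzero, and derive a contradiction. Let $U$ be a minimal effective divisor supported on $C$ such that the surjection $H^1(\cE) \to H^1(\cE|_U)$ is bijective. (This is an analogue of the cohomological cycle of a surface singularity \cite[Chapter 4]{Rei}.) Set $Y := U_{\mathrm{red}}$.

\medskip
\noindent \underline{Step 3.} The numbers $d_Y$ and $U \cdot Y^c$ are bounded, and each connected component of $Y$ has positive genus.

By duality, $H^1(\cE|_U)$ has the same length as $\Hom(\cE, \omega_{\cC/R}(U)|_U)$. For a component $\Gamma$ of $Y$, the maps vanishing on $\Gamma$ form the corresponding module for $U - \Gamma$. By minimality, this is a proper submodule. As $\kk$ is infinite, we obtain a map
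\[
\varphi \colon E|_Y \ \to \ L := \omega_{\cC/R}(U)|_Y
\]
which is nonzero on every component. Since $E$ is generated, $L$ has nonnegative degree on every component.

Let $Y_0$ be a connected component of $Y$, and $U_0$ the part of $U$ supported on it. Since $U_0 \cdot C = 0$, we have
\[
0 \ \le \ \deg L|_{Y_0} \ = \ \omega_{Y_0} - U_0 \cdot Y^c \ \le \ \omega_{Y_0} - Y_0 \cdot Y^c \ = \ 2 p_a(Y_0) - 2 .
\]
Thus $p_a(Y_0) \ge 1$, and $Y$ has at most $g$ connected components. Summing over them and using Step 2, we see that $\deg L$ and $U \cdot Y^c$ are bounded. Hence $h^0(L) \le \deg L + g$ is bounded. Applying (\ref{TestQuot}) to the kernel of $\varphi \colon V \to H^0(L)$, we obtain $d_Y \le (r+1) \nu \, h^0(L)$, as desired.

\medskip
\noindent \underline{Step 4.} The space $V$ contains $H^0 \left( \cE(-U-Y)|_{Y^c} \right)$, and the number of components with $d_i > 0$ is bounded.

The exact sequence
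\[
0 \ \to \ \cE(-U-C) \ \to \ \cE(-U-Y) \ \to \ \cE(-U-Y)|_{Y^c} \ \to \ 0
\]
is contained in $0 \to \cE(-C) \to \cE \to E \to 0$. For a section of $\cE(-U-Y)|_{Y^c}$, therefore, the obstruction to lifting to $\cE$ lies in the image of $H^1(\cE(-U-C)) \to H^1(\cE(-C))$. As $C$ is a principal divisor, this map is zero by the choice of $U$. This proves the first statement.

In particular, Lemma \ref{Tests} (b) applies to every chain disjoint from $Y$. At most $U \cdot Y^c$ components of $Y^c$ meet $Y$. After removing these, the components of $Y$ and the nonexceptional components, we are left with a bounded number of chains, each of degree at most $r$. As $d_Y$ is bounded, the second statement follows.

\medskip
\noindent \underline{Step 5.} We obtain a contradiction.

Let $c$ be a positive integer, depending only on $g$ and $r$, with $c \ge (U+Y) \cdot Y^c$. Set $s := 2cg + 2$. Call a component \textsl{large} if it is not contained in $Y$ and $\mu_{\min}(E_i) \ge 2g + s b_i$, where $b_i$ is the number of branches on $C_i$. Let $Z'$ be the union of the components which are not large. By Steps 1 to 4, both $d_{Z'}$ and the number of branches on large components are bounded. In particular, $Z' \ne C$.

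Let $Z$ be the union of those connected components of $Z'$ which meet $Y$. Each of them has positive genus and meets $Z^c$, so $\omega_Z \ge 1$. Every component of $Z^c$ which meets $Z$ is large, so Lemma \ref{Tests} (c) applies. We have $\gamma_j \le rg$ by (\ref{Codim}), and $\gamma_j = 0$ for $j \ge c$ by Step 4. Therefore,
\[
d_Z + \frac{rks}{2} \ \ge \ m \left( r - \frac{2crg}{2cg+2} \right) \ = \ \frac{mr}{cg+1} .
\]
The left hand side is bounded, so this is impossible for large $d$.

\medskip
\noindent \underline{Step 6.} We complete the proof.

We have shown that $H^1(\cE) = 0$. Hence $h^1(E) = 0$ and $V = H^0(E)$. By Step 2, all $\omega_i$ are nonnegative. By Lemma \ref{Tests} (b), on contracting the inserted components we obtain a Gieseker pair.

Now define large components and $Z'$ as in Step 5, but with $Y = \emptyset$ and $s = 1$. Then (\ref{TestCurve}) for $Z'$, with $\gamma = 0$, shows that $\omega_{Z'} = 0$. Thus every nonexceptional component is large. We may therefore apply (\ref{TestCurve}) to the union of one component $C_i$ with all the exceptional components. This gives $d_i \ge r m \omega_i - O(1)$. Since $\sum d_i = \sum r m \omega_i$, in fact $d_i = r m \omega_i + O(1)$. By Step 1, the pair is uniform.
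\end{proof}

\section{Chow weights of Gieseker pairs} \label{Weights}

Throughout this section, $(C,E)$ is a uniform Gieseker pair and $V = H^0(C,E)$. We will compare $w$ with $A + \eta B$.

For two subspaces $P$ and $P'$ of a vector space, put $\dist(P,P') := \dim(P+P') - \dim(P \cap P')$. This is a metric. Summing over all indices $t$, we obtain a metric on filtrations. If two filtrations of $E|_p$ have weight differences $\delta_j$ in a common adapted basis, then their distance is $\sum_j |\delta_j|$, and the distance between the induced filtrations of $\End E|_p$ is $\sum_{j,l} |\delta_j - \delta_l|$. Consequently,
\[
\| \delta \| \ := \ \frac12 \sum_{j<l} |\delta_j - \delta_l| + \frac{\eta}{2} \sum_j |\delta_j|
\]
also defines a metric on filtrations of $E|_p$. Using $\nu = 2m\varepsilon$, we can write
\begin{equation} \label{AetaB}
A(G) + \eta B(G) \ = \ \Theta(G) + \sum_p \| \delta(p) \| ,
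\end{equation}
where
\[
\Theta(G) \ := \ \sum_i \sum_{t \ge 1} \left( d_i \rk G_{i,t} + \deg G_{i,t} - (r+1) \nu \left( \deg G_{i,t} - \frac{\omega_i}{2} \rk G_{i,t} \right) \right) .
\]

\subsection{A lower bound}

We say that $V_\bullet$ is \textsl{tame} if $F_{i,t}$ is positive for every $t$ and every nonexceptional $C_i$.

\begin{proposition} \label{Lower}
Let $V_\bullet$ be tame, with saturation $G$. Then $w(V_\bullet) \ge A(G) + \eta B(G)$. If $G$ is trivial and $V_\bullet$ is not, then $w(V_\bullet) > 0$.
\end{proposition}

\begin{proof}
Let $U_{p,t}$ be the image of $V_t$ in $E|_p$. By Lemma \ref{Vanishing},
\begin{equation} \label{DimBound}
\dim V_t \ \le \ \sum_i \chi(F_{i,t}) - \sum_p \dim U_{p,t} .
\end{equation}
Let $x \in C_i$ be a branch over $p$. Then $U_{p,t} \subseteq G_{i,t}|_x$ for all $t$. Let $h_x$ be the vector of weight differences of these two filtrations, and $|h_x|$ the sum of its entries. The entries are the numbers $h_j$ attached to $M_x \subseteq N_x$ in Lemma \ref{Lech}; in particular, $|h_x| \le \ell_x$. If $x$ is not a branch, we set $h_x = 0$.

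For each of the two branches $x$ over $p$, we have $\sum_{t \ge 1} \dim U_{p,t} = \sum_{t \ge 1} \rk G_{i,t} - |h_x|$. We average over the two branches and sum (\ref{DimBound}) over $t$, obtaining
\[
\sum_{t \ge 1} \dim V_t \ \le \ \sum_i \sum_{t \ge 1} \left( \deg G_{i,t} - \frac{\omega_i}{2} \rk G_{i,t} \right) - \sum_x \left( \ell_x - \frac{|h_x|}{2} \right) .
\]
By Lemma \ref{Volume}, therefore, $w(V_\bullet) \ge \Theta(G) + \sum_x \theta_x$, where
\[
\theta_x \ := \ \left( (r+1) \ell_x - e_x - \frac{r+1}{2} |h_x| \right) + \eta \left( \ell_x - \frac{|h_x|}{2} \right) .
\]
By Lemma \ref{Lech}, we have $\theta_x \ge \| h_x \|$, and $\theta_x > 0$ if $\ell_x > 0$. If $x$ and $y$ are the branches over $p$, the triangle inequality gives $\| h_x \| + \| h_y \| \ge \| \delta(p) \|$. The first statement now follows from (\ref{AetaB}).

Suppose that $G$ is trivial, of weight $\tau$, and that $w(V_\bullet) = 0$. As $\Theta(G) = 0$, all $\ell_x$ vanish and (\ref{DimBound}) is an equality. Then $V_\tau = V$ and $V_{\tau+1} = 0$.
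\end{proof}

\subsection{Attaining the bound}

\begin{proposition} \label{Upper}
Let $G$ be a filtration of $(C,E)$ such that $G_{i,t}$ is positive for every $t$ and every nonexceptional $C_i$. Then there is a filtration $V_\bullet$ with $w(V_\bullet) \le A(G) + \eta B(G)$ whose saturation agrees with $G$ on the nonexceptional components.
\end{proposition}

\begin{proof}
Firstly, we modify $G$ on each maximal chain $T$. The adjacent nonexceptional components give filtrations of the fibres at the ends $p$ and $q$ of $T$, which we call the \textsl{outer} filtrations. By Lemma \ref{Splitting}, there is a splitting $E|_T = \bigoplus L_j$ compatible with them. Let $\alpha_j$ and $\beta_j$ be the outer weights of $L_j$ at $p$ and $q$. If $L_j$ is trivial, we give it weight $\min(\alpha_j, \beta_j)$ on every component of $T$. Otherwise, we give it weight $\max(\alpha_j, \beta_j)$ on the component where it has degree one, weight $\alpha_j$ on the components nearer to $p$, and weight $\beta_j$ on those nearer to $q$. Let $G'$ be the resulting filtration of $(C,E)$. We claim that
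\begin{equation} \label{Minimal}
A(G') \ \le \ A(G) \qquad \hbox{and} \qquad B(G') \ \le \ B(G) .
\end{equation}

Let $P$ be either $E|_T$ or $\End E|_T$. Then $G$ induces filtrations $P_{i,\bullet}$ on the components of $T$, and outer filtrations $P_{p,\bullet}$ and $P_{q,\bullet}$. Let $\Delta_t$ be the sum, over all nodes on $T$ including its ends, of the distance between the $t$th steps on the two sides. Put
\[
b_t(P) \ := \ \frac{\Delta_t}{2} - \sum_{C_i \subseteq T} \deg P_{i,t} .
\]
Then $T$ and its nodes contribute $\sum_{t \ge 1} b_t(E|_T)$ to $B$, and $\frac12 \sum_{t \in \mathbb{Z}} b_t(\End E|_T)$ to $A$. For the latter, note that a full flag on $C_i$ with quotients of degree $a_j$ and weight $\tau_j$ contributes $\sum_j \tau_j (d_i - r a_j) = -\frac12 \sum_{j,l} (\tau_j - \tau_l)(a_j - a_l)$ to $A$.

Let $H_t \subseteq H^0(P)$ be the space of sections whose values at the ends lie in $P_{p,t}$ and $P_{q,t}$. Let $\cP_t \subseteq P$ be the sheaf of sections which satisfy the same two conditions, and also lie in $P_{i,t}$ on each component. Counting the conditions at the nodes, we find that
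\begin{equation} \label{ChainChi}
\frac{\dim P_{p,t} + \dim P_{q,t}}{2} - b_t(P) \ = \ \chi(\cP_t) \ \le \ h^0(\cP_t) \ \le \ \dim H_t .
\end{equation}
As $H_t$ depends only on the outer filtrations, (\ref{Minimal}) will follow if $\chi(\cP_t) = \dim H_t$ for $G'$.

We may check this for each summand $N = L_j$ or $N = L_j \otimes L_l^{-1}$ of $P$. List the weights of $N$ in order along $T$, beginning and ending with the outer weights. By the definition of $G'$, this sequence is monotone if $N$ is trivial. Otherwise, the components on which $N$ has nonzero degree divide it into monotone stretches. It has a peak at a component of degree $1$, and a trough at a component of degree $-1$. Now each maximal interval on which the weight is at least $t$ contributes to $\chi(\cP_t)$ the degree of $N$ on the interval, plus the number of outer positions in it, minus one. Let $\sigma_p$ be $1$ if the outer weight at $p$ is at least $t$, and $0$ otherwise; define $\sigma_q$ similarly. Up to exchanging $p$ and $q$ there are four cases, and in each of them $\chi(\cP_t)$ and $\dim H_t$ both have the value shown:
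\[
\begin{array}{l|cccc}
\hbox{nonzero degrees of $N$, from $p$ to $q$} & \hbox{none} & (1) & (-1) & (1,-1) \\ \hline
\hbox{value} & \sigma_p \sigma_q & \sigma_p + \sigma_q & 0 & \sigma_p
\end{array}
\]
This proves (\ref{Minimal}).

For each node $p$ of $C$, let $U_{p,t}$ be the intersection of the $t$th steps of $G'$ at the two branches. Let $F_{i,t} \subseteq G'_{i,t}$ be the subsheaf of sections whose value at each branch lies in the corresponding $U_{p,t}$. On a maximal chain, one sees summand by summand that the $F_{i,t}$ are generated by the space $H_t \subseteq H^0(E|_T)$. Thus Lemma \ref{Vanishing} gives a filtration $V_\bullet$ such that $V_t$ generates each $F_{i,t}$, and (\ref{DimBound}) is an equality. Its saturation is $G'$.

We follow the proof of Proposition \ref{Lower} for this $V_\bullet$. Away from the branches, $\ell_x = 0$. At the branches $x$ and $y$ over $p$, the modules have the form $\bigoplus_j (u, z^{h_j})$, and $h_x$ and $h_y$ are the positive and negative parts of $\delta(p)$. By the case of equality in Lemma \ref{Lech},
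\[
\theta_x + \theta_y \ = \ \| h_x \| + \| h_y \| \ = \ \| \delta(p) \| .
\]
Hence $w(V_\bullet) = A(G') + \eta B(G')$, and we conclude by (\ref{Minimal}).
\end{proof}

\subsection{The balanced condition}

It remains to relate $A + \eta B$ to Definition \ref{DefnBalanced}.

\begin{proposition} \label{Lexico} \quad
\begin{enumerate}
\item[(a)] If $(C,E)$ is balanced, then $A(G) + \eta B(G) \ge 0$ for all $G$, with equality only if $A(G) = B(G) = 0$.
\item[(b)] If $X(E,V)$ is Chow semistable (resp., stable), then $(C,E)$ is balanced (resp., stably balanced).
\end{enumerate}
\end{proposition}

\begin{proof}
Given $G$, refine it to a full flag on each component, and at each node choose a basis adapted to the two flags. Keep these fixed and let the weights vary. They range over a cone of bounded dimension, on which each $\delta_j(p)$ is a difference of two coordinates. The hyperplanes $\delta_j(p) = 0$ and $\delta_j(p) = \delta_l(p)$ divide it into rational cones on which $A$ and $B$ are linear. For given $g$ and $r$, only finitely many cones can arise. Therefore, the weights of $G$ are a positive linear combination of those of certain filtrations with bounded integer weights, and $A(G)$ and $B(G)$ are given by the same linear combination. We call filtrations whose weights satisfy this bound \textsl{small}.

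For a small filtration, $A \in \frac12 \mathbb{Z}$. Also $rB - A$ is bounded, because $d_i - r m \omega_i$ is bounded. As $\eta$ is small, $A + \eta B$ has the sign of $A$ if $A \ne 0$, and the sign of $B$ otherwise. Part (a) follows.

If $(C,E)$ is not balanced, it follows also that some small $G$ has $A(G) \le 0$ and $A(G) + \eta B(G) < 0$. If $(C,E)$ is balanced but not stably balanced, then some small $G$ has $A(G) = B(G) = 0$ and nonconstant weights on the nonexceptional components. In either case, $A(G) \le 0$ is a sum of a bounded number of terms, each of which is at least $-O(1)$ by uniformity. Thus each term is bounded. By (\ref{PosCrit}), the $G_{i,t}$ on nonexceptional components are positive. Proposition \ref{Upper} now gives a nontrivial $V_\bullet$ with $w(V_\bullet) < 0$ in the first case, and $w(V_\bullet) \le 0$ in the second. This proves (b).
\end{proof}

\section{The moduli space of scrolls} \label{Classification}

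\subsection{Existence of semistable scrolls}

We use the following case of \cite[Theorem 1.1]{Sey}. If $E$ is a stable bundle over a smooth complex curve of genus $g \ge 2$ and $L$ is an ample line bundle, then the linearly normal scroll of $E \otimes L^a$ is Chow stable for all $a \gg 0$.

\begin{lemma} \label{Existence}
The cycle of a general point of $\cH$ is Chow semistable.
\end{lemma}

\begin{proof}
As $\cH$ is irreducible and the condition is open, it suffices to find one such point. Apply the above result with $\deg L = 1$, to one stable bundle of each degree modulo $r$. For all large $d$, this gives a Chow semistable smooth scroll over $\mathbb{C}$. By openness, there is one over a number field. This settles the case of characteristic zero.

If $\kk$ has positive characteristic, we regard this scroll as defined over a finite extension of the fraction field of the Witt ring of $\kk$. After a further extension, there is a semistable lattice. By Theorem \ref{Potential} and Lemma \ref{Geometry}, the corresponding limit is a point of $\cH$.
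\end{proof}

\subsection{Comparing two limits}

Let $R = \kk[[z]]$. Consider an $R$-point $(\cC, \cE)$ of $\cH$ whose generic fibre is smooth, and whose special fibre $(C,E)$ is a uniform Gieseker pair. Set $\Lambda := V \otimes R$. A second lattice $\Lambda' \subset V \otimes K$ induces filtrations
\[
V_t \ := \ \mathrm{Im} \left( \Lambda \cap z^t \Lambda' \to \Lambda / z \Lambda \right) \qquad \hbox{and} \qquad V'_t \ := \ \mathrm{Im} \left( \Lambda' \cap z^t \Lambda \to \Lambda' / z \Lambda' \right) .
\]
We scale $\Lambda'$ so that it contains $\Lambda$. Then $\Lambda$ has a basis $v_a$ such that the $z^{-\lambda_a} v_a$ form a basis of $\Lambda'$, where $\lambda_a \ge 0$. The weights of $V_\bullet$ are the $\lambda_a$, and those of $V'_\bullet$ are the $-\lambda_a$. Hence
\begin{equation} \label{Opposite}
\dim V_t + \dim V'_{1-t} \ = \ n .
\end{equation}
Such opposite filtrations are familiar from \cite{Lan} and \cite{AHH}. Here they force tameness.

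\begin{lemma} \label{Tame}
If $\Lambda'$ is semistable, then $V_\bullet$ is tame.
\end{lemma}

\begin{proof}
A finite base change only reindexes the subspaces $V_t$. Thus we may assume that $\Lambda'$ defines a stable map $(\cC', \cE')$ over $R$. By Theorem \ref{Potential}, its special fibre $(C', E')$ is a uniform Gieseker pair. As $\cC$ and $\cC'$ have the same stable model, we can identify the nonexceptional components of $C$ and $C'$, and also the local rings of $\cC$ and $\cC'$ at their generic points.

Fix $t$, and let $C_i$ be nonexceptional. Let $\rho_i$ and $\rho_i'$ be the ranks of the subsheaves of $E_i$ and $E_i'$ generated by $V_t$ and $V'_{1-t}$ respectively. The stalks of $\cE$ and $\cE'$ at the generic point of $C_i$ are two lattices in one vector space of dimension $r$, containing $\Lambda$ and $\Lambda'$ respectively. The analogue of (\ref{Opposite}) for these lattices gives $\rho_i + \rho_i' \le r$.

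In what follows we sum over the nonexceptional components, the others contributing $O(1)$. As $(C',E')$ is uniform, $\dim V'_{1-t} \le \sum m \omega_i \rho_i' + O(1)$. Since $n = \sum r m \omega_i + O(1)$, it follows from (\ref{Opposite}) that
\[
\sum \deg F_{i,t} \ \ge \ \dim V_t - O(1) \ \ge \ \sum m \omega_i \rho_i - O(1) .
\]
As $(C,E)$ is uniform, $\deg F_{i,t} \le m \omega_i \rho_i + O(1)$ for each $i$. Therefore also $\deg F_{i,t} \ge m \omega_i \rho_i - O(1)$ for each $i$, and we conclude by (\ref{PosCrit}).
\end{proof}

\begin{theorem} \label{Main}
There is an integer $d_0(g,r)$, independent of $\kk$, such that the following holds for $d \ge d_0(g,r)$. The Chow semistable (resp., stable) points of $\cS$ are exactly the cycles $X(E,V)$ where $(C,E)$ is balanced (resp., stably balanced) and $V \cong H^0(C,E)$. The triple $(C,E,V)$ is determined by the cycle.
\end{theorem}

\begin{proof}
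Each point of $\cS$ is the cycle of a limit. By Theorem \ref{Potential} and Proposition \ref{Lexico} (b), a semistable or stable point has the stated form. By Lemmas \ref{BalancedUniform} and \ref{Geometry}, a balanced pair with $V \cong H^0(C,E)$ defines a point of $\cH$. Thus its cycle belongs to $\cS$, and by the same lemmas it determines the triple.

Suppose that $(C,E)$ is balanced. Let $(\cC, \cE)$, $\Lambda'$ and the $v_a$ be as above. Write the Chow form of the family in the basis $v_a$ as $\Phi = \sum c_\alpha x^\alpha$, where the $c_\alpha \in R$ are not all divisible by $z$. Set
\[
b \ := \ \max_\alpha \left( \langle \alpha, \lambda \rangle - \val c_\alpha \right) \ \ge \ \vol(V_\bullet) .
\]
The Chow form in the basis $z^{-\lambda_a} v_a$, normalised in the same way, is
\[
\Phi' \ = \ z^b \sum c_\alpha z^{-\langle \alpha, \lambda \rangle} x^\alpha .
\]
Thus for any homogeneous $\SL_n$-invariant $J$ of degree $q > 0$, we have
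\begin{equation} \label{Invariant}
\val J(\Phi') \ = \ \val J(\Phi) + q \left( b - \vol(V_\bullet) + w(V_\bullet) \right) .
\end{equation}

By Lemma \ref{Existence}, we may choose $(\cC, \cE)$ with Chow semistable generic fibre. After a base change, we may take $\Lambda'$ to be semistable, and then choose $J$ with $\val J(\Phi') = 0$. By Lemma \ref{Tame} and Propositions \ref{Lower} and \ref{Lexico} (a), we have $w(V_\bullet) \ge 0$. Now (\ref{Invariant}) gives $\val J(\Phi) = 0$. Hence $X(E,V)$ is Chow semistable.

Lastly, suppose that $(C,E)$ is stably balanced, and let $V_\bullet$ be any filtration with $w(V_\bullet) = 0$. We must show that it is trivial. Choose an adapted basis $v_a$ of $V$, with weights $\lambda_a$. After a sufficiently ramified base change of $(\cC, \cE)$, each $c_\alpha$ which is not a unit has such large valuation that $b = \vol(V_\bullet)$. As $X(E,V)$ is semistable, (\ref{Invariant}) shows that the lattice $\Lambda' := \bigoplus R z^{-\lambda_a} v_a$ is semistable. It induces $V_\bullet$, which is therefore tame.

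By Propositions \ref{Lower} and \ref{Lexico} (a), the saturation $G$ satisfies $A(G) = B(G) = 0$. Thus $G$ has a single weight $\tau$ on the nonexceptional components. The sections in $V_{\tau+1}$ vanish on all these components, so $V_{\tau+1} = 0$ by the definition of a Gieseker pair. Now we compare $G$ with the trivial filtration of weight $\tau$, using (\ref{ChainChi}) for $P = E|_T$. This gives
\[
0 \ = \ B(G) \ = \ \sum_T \sum_{t=1}^{\tau} \left( h^0(E|_T) - \chi(\cP_t) \right) ,
\]
where $T$ runs over the maximal chains. Hence for $t \le \tau$, the sheaf $\cP_t$ contains every section of the generated bundle $E|_T$. Thus $G$ is trivial, and by Proposition \ref{Lower} so is $V_\bullet$.
\end{proof}

\subsection{The quotient}

\begin{theorem} \label{Moduli}
For $d \ge d_0(g,r)$, the moduli functor of balanced pairs is corepresented by a normal irreducible projective variety $\Sbar$ of dimension $(r^2+3)(g-1)+1$. It has the following properties.
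\begin{enumerate}
\item[(a)] There is a finite bijective morphism $\Sbar \to \cS \git \SL(V)$.
\item[(b)] Isomorphism classes of stably balanced pairs form a dense open subset.
\item[(c)] Taking the stable model of $C$ defines a morphism $\Sbar \to \overline{M}_g$. The preimage of $M_g$ is the moduli space of smooth curves equipped with a semistable bundle of rank $r$ and degree $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $H \subseteq \cH$ be the preimage of the semistable locus $\cS^{ss}$. It is open, hence smooth and irreducible. By Theorems \ref{Potential} and \ref{Main} and Proposition \ref{Lexico} (b), it is the locus of balanced pairs, and $H \to \cS^{ss}$ is bijective. The stack of balanced pairs is then $[H/\GL(V)]$.

We claim that $H \to \cS^{ss}$ is proper. In the valuative criterion, we may assume that the generic point lies in the dense open locus of smooth curves. After a finite extension we obtain a limit with semistable cycle, and by Theorem \ref{Potential} and Lemma \ref{Geometry} this belongs to $H$. Thus $H \to \cS^{ss}$ is proper, and so finite.

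Let $\widetilde{\cS}$ be the normalisation of $\cS$ in the function field of $H$. Then $H$ is the preimage of $\cS^{ss}$ in $\widetilde{\cS}$. Finite equivariant maps preserve stability and semistability, so $H = \widetilde{\cS}^{ss}$ for the pulled back polarisation, and the stable points are the stably balanced pairs. We set $\Sbar := \widetilde{\cS} \git \SL(V)$. This is a normal irreducible projective variety and a good quotient of $H$. Hence it corepresents the functor, and (b) holds.

The equivariant homeomorphism $H \to \cS^{ss}$ gives a bijection on closed orbits, and (a) follows. The morphism $H \to \overline{M}_g$ is invariant, so it descends to $\Sbar$. If the stable model of a Gieseker pair is smooth, then so is $C$, and this gives (c). The dimension is $(3g-3) + (r^2(g-1)+1)$.
\end{proof}

\begin{remark}
Tensoring with $\omega_C$ preserves Gieseker pairs and leaves $A$ and $B$ unchanged. Thus for $d \ge d_0(g,r)$, the variety $\Sbar$ depends only on the class of $d$ modulo $r(2g-2)$.
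\end{remark}

\section{Comparison with slope stability and linear stability} \label{Comparison}

For smooth curves, we obtain Morrison's equivalence for scrolls in every rank and every characteristic, with a degree bound independent of the curve and the bundle. In positive characteristic, no hypothesis on Frobenius pullbacks of $E$ is needed. We also obtain a positive answer to \cite[Question 1.3]{CH} for the scrolls considered here.

\begin{corollary}
Let $C$ be smooth, and let $E$ be very ample of degree $d \ge d_0(g,r)$ with $H^1(C,E) = 0$. Then the linearly normal scroll $\pe$ is Chow (semi)stable if and only if $E$ is (semi)stable. In particular, this holds if the scroll is linearly (semi)stable.
\end{corollary}

\begin{proof}
The scroll defines a point of $\cH$, so the first statement follows from Theorems \ref{Potential} and \ref{Main} and Proposition \ref{Lexico} (b).

For the second, we recall from \cite[{\S} 3.2]{CH} that linear semistability gives
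\[
\frac{\deg F}{h^0(F) - \rk F} \ \ge \ \frac{d}{n-r}
\]
for each generated subsheaf $F \subset E$ of positive degree such that $E/F$ is not trivial. Linear stability gives strict inequality. Let $F \subset E$ be a proper semistable subbundle with $\mu(F) \ge \mu(E)$. As $d$ is large, $F$ is generated and nonspecial. As $H^1(C,E) = 0$, the quotient $E/F$ is not trivial. The inequality becomes
\[
\frac{\mu(F)}{\mu(F) - g} \ \ge \ \frac{\mu(E)}{\mu(E) - g} ;
\]
that is, $\mu(F) \le \mu(E)$. Thus linear (semi)stability implies (semi)stability of $E$.
\end{proof}

Our final example shows that the equivalence with slope stability fails at the boundary, even for vector bundles over irreducible curves.

\begin{example} \label{StableUnstable}
Let $C$ be irreducible with two nodes, and let $d$ be large and odd. On the normalisation, choose line bundles $L_1$ and $L_2$ of degree $\frac{d+3}{2}$ and $\frac{d-3}{2}$ respectively. Glue $L_1 \oplus L_2$ to a bundle $E$ over $C$ in such a way that, at each node, the two fibres of $L_1$ are distinct lines. Then $\chi(E)/2 = \chi(L_2) - \frac12$.

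Let $F \subset E$ have rank one. If $F$ is generically equal to $L_1$, then its sections vanish at all four branches, and $\chi(F) \le \chi(L_1) - 4 = \chi(L_2) - 1$. Otherwise, $F$ lies in a line subbundle of degree at most $\deg L_2$ on the normalisation, and $\chi(F) \le \chi(L_2) - 2$. Thus $E$ is slope stable, and defines a stable point of the moduli space of \cite{Pan}.

Now give weight one to $L_1$ and weight zero to the quotient. Then $\delta(p) = (1,-1)$ at both nodes, and
\[
A(G) \ = \ d - (d+3) + 1 + 1 \ = \ -1 .
\]
The pair $(C,E)$ is uniform but not balanced. By Proposition \ref{Lexico} (b), its scroll is Chow unstable.
\end{example}

\end{document}
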